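# The Weisfeiler–Leman stable partition in truly subcubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the coherent closure of a coloured graph on $n$ vertices, that is, the stable partition of the classical two-dimensional Weisfeiler–Leman algorithm, in randomized time $\tilde O(n^{11/4})$. The best previous bound was $O(n^3\log n)$, proved by Immerman and Lander in 1990. The algorithm is built on a decoupling idea of Kiefer and Schweitzer. Its analysis uses an entropy inequality for chains of matrix algebras.

## 1. Introduction

The two-dimensional Weisfeiler–Leman algorithm (2-WL) [17] refines a colouring of the pairs of vertices until it becomes a coherent configuration. The result, the *coherent closure*, is a basic tool in isomorphism testing and algebraic combinatorics. It also decides equivalence in the three-variable counting logic $C^3$ [2, 10].

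**Previous results.** Immerman and Lander [10] compute the coherent closure in time $O(n^3\log n)$. Skresanov [16] records this as the best known bound, and it is still the bound used in 2026 [4, 14].

One round of 2-WL reduces to a randomized matrix product; see [12, 16]. The number of rounds was bounded by $O(n^2/\log n)$ by Kiefer and Schweitzer [12], by $O(n\log n)$ by Lichter, Ponomarenko and Schweitzer [13], and by $O(n)$ by Döring and Neuen [3]. But $\Omega(n)$ rounds can be necessary [6]. So one matrix product per round gives at best cubic time, even if matrices can be multiplied in quadratic time.

**New results.** We show that the cubic barrier can be broken. We work on a word RAM, and $\tilde O$ hides powers of $\log n$.

**Theorem 1.** There is a randomized algorithm that, given a colouring of $V\times V$ with $|V|=n$, runs in time $\tilde O(n^{11/4})$ and outputs the coherent closure with probability at least $1-1/n$.

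By the usual reduction to the disjoint union, the same time suffices to decide whether two graphs are distinguished by 2-WL, or equivalently by $C^3$.

**Theorem 2.** If every vertex colour class of the input has size at most $t$, then time $\tilde O(n^2t^3)$ suffices, without fast matrix multiplication.

For bounded $t$, this is nearly linear in the size of the output. We do not claim that the exponent $11/4$ is optimal, and we do not obtain a deterministic algorithm.

**Method.** Kiefer and Schweitzer [12] count rounds by means of a game. An adversary refines the colouring arbitrarily, and a second player responds with "clean-up" steps and further refinement. Their bounds hold against every adversary. Small and large vertex classes can therefore be accounted for separately, although changes in one trigger changes in the other.

We use this principle to design an algorithm. It has separate procedures for tiny, intermediate and large vertex classes, and the analysis of each treats the others as the adversary.

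For large classes we *correct* a matrix product instead of computing it, in the spirit of [7]. This has a substantial fixed cost per call, so we must bound the number of calls. We do so with an uncertainty principle: splitting off a dense relation changes many pairs, while splitting off a sparse relation changes the generated algebra on a large subspace.

## 2. Preliminaries

### Partitions

Logarithms are binary. We identify subsets of $V\times V$ with 0/1 matrices. For $W\subseteq V$, let $1_W$ be the diagonal indicator matrix of $W$. We write $A_{XZ}=1_XA1_Z$, viewed as an $X\times Z$ matrix when convenient.

For a partition $P$ of $V\times V$, let $\langle P\rangle$ be the linear span of its classes. It consists of the *class-constant* matrices. Call $P$ *clean* if the following hold.

1. The diagonal is a union of classes. The sets $X$ for which $1_X$ is a class are the *fibres*.
2. The transpose of a class is a class.
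3. Every class lies in a *block* $X\times Z$, where $X,Z$ are fibres. It has equally many entries in each row of that block, and equally many in each column.

A class then meets every row and column of its block. So it has at least $\max(|X|,|Z|)$ elements, and the block has at most $\min(|X|,|Z|)$ classes. A class-constant matrix is determined on a block by any one column.

A triple of fibres $(X,Y,Z)$ is *closed* if $RS\in\langle P\rangle$ for all classes $R\subseteq X\times Y$ and $S\subseteq Y\times Z$. Otherwise it is *open*. By transposition, $(X,Y,Z)$ is closed exactly when $(Z,Y,X)$ is. A block $X\times Z$ is *dirty* if some triple $(X,Y,Z)$ is open.

A clean partition with no open triple is *coherent*. The coherent closure $P^*$ is the coarsest coherent refinement of the input.

To *refine by* a matrix is to split each class according to the entries of that matrix. A refinement is *sound* if $P^*$ still refines the result. Refining by a matrix in $\langle P^*\rangle$ is sound, and so is splitting a fibre along a union of fibres of $P^*$. If sound refinements lead to a coherent partition, that partition is $P^*$.

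A pair is *halved* when its class is replaced by one of at most half the size. Each pair is halved at most $2\log n$ times.

Classes carry names. When a class splits, a largest part keeps the name and the other parts get new names. Fibres are named in the same way, with names in $\{1,\dots,n\}$. Thus every pair and every vertex is renamed $O(\log n)$ times. At most $2n^2$ sets are ever classes, at most $2n$ are ever fibres, and there are fewer than $n$ fibre splits.

### Cited results

**(A)** A subalgebra of $\mathbb C^{n\times n}$ closed under conjugate transposition (a $*$-algebra) is semisimple. A strictly increasing chain of semisimple subalgebras has at most $2n$ members [13].

**(B)** Fix the constants $\omega=2.3714$ and $\beta=2.0428$. Two $m\times m$ matrices can be multiplied in $O(m^\omega)$ operations, and an $m\times m$ matrix by an $m\times\lceil\sqrt m\rceil$ matrix in $O(m^\beta)$ operations [1, Table 1].

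**(C)** For $m\le m'$, the lexicographically first column basis of an $m\times m'$ matrix can be found in $O(m^{\omega-1}m')$ operations. A nonsingular $m\times m$ matrix can be inverted in $O(m^\omega)$ operations [11].

### Parameters and the exact model

Assume that $n$ is large. Choose powers of two
$$t=\Theta(n^{1/4}),\qquad g=\Theta(n^{35/64}).$$
A fibre is *tiny* if its size is at most $t$, and *large* if its size exceeds $g$. A block is large if both its fibres are. The *scale* of a fibre $X$ is $\lceil\log|X|\rceil$. The scale of a triple is the largest scale of its members.

Take indeterminates $\xi_c,\eta_c$ for every class name $c$, and two vectors $u,v$ of indeterminates indexed by $V$. Write $u_W=1_Wu$ and $v_W=1_Wv$. If the class of $(x,y)$ currently has name $c$, put
$$M(x,y)=\xi_c,\qquad N(x,y)=\eta_c.$$
The coefficients of the monomials in $MN$ are the products of two classes. Hence $(X,Y,Z)$ is closed exactly when $M_{XY}N_{YZ}$ is class-constant. Likewise, $X\times Z$ is dirty exactly when $(MN)_{XZ}$ is not class-constant.

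Until Section 8 we work in the *exact model*, where arithmetic with rational functions in the indeterminates has unit cost. "With high probability" means with failure probability at most $n^{-c}$, for any desired constant $c$.

## 3. Clean-up and tiny fibres

The first lemma is Hopcroft's smaller-half technique [9].

**Lemma 3.** We can keep $P$ clean, by sound refinements, under the following requests:

- refine by a matrix of $\langle P^*\rangle$, given by its nonzero entries;
- register a 0/1 matrix $G\in\langle P^*\rangle$ as a *generator*, after which $G\langle P\rangle\subseteq\langle P\rangle$ is also maintained.

The total time is $\tilde O(n^2+n\sum_G|G|+L)$, where $L$ is the total length of the refinement requests.

*Proof.* First separate the diagonal from the other pairs. Then $P$ is clean exactly when $\langle P\rangle$ is invariant under three linear operators:

- transposition;
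- copying each diagonal entry across its row;
- forming the diagonal matrix of row sums.

Each has $n^2$ nonzero coefficients. A generator adds the operator $A\mapsto GA$, which has $n|G|$ nonzero coefficients. All these operators preserve $\langle P^*\rangle$.

When an operator $\Theta$ is introduced, refine by $\Theta(C)$ for every current class $C$. Whenever a class splits, put copies of all parts except a largest one in a queue. While the queue is nonempty, remove a set $D$ and refine by $\Theta(D)$ for every operator $\Theta$.

For each $\Theta$, the space $\langle P\rangle$ stays spanned by the queued sets together with matrices that $\Theta$ maps into $\langle P\rangle$. So it is invariant when the queue is empty.

Each pair is queued $O(\log n)$ times, so each nonzero coefficient is read $O(\log n)$ times. Refining by a sparse matrix takes time nearly linear in its support: the untouched part of a class is enumerated only when it is smaller than some touched part. ∎

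**Lemma 4.** At an additional total cost of $\tilde O(n^2t^3)$, we can also keep every triple of tiny fibres closed.

*Proof.* When a vertex first belongs to a tiny fibre, call that fibre its *cell*. Cells are disjoint and never change.

Each generator will be a class between tiny fibres at the time of its registration, and will be registered together with its transpose. So it lies in a product of two cells. Let $\mathcal A$ be the unital algebra generated by the generators. Lemma 3 gives $\mathcal A\langle P\rangle\subseteq\langle P\rangle$, and hence $\mathcal A\subseteq\langle P\rangle$.

For each vertex $z$ in a cell, maintain a basis of $\mathcal Ae_z$, where $e_z$ is the unit vector. Start with $e_z$, apply each generator to each basis vector, and keep the results that are linearly independent. Every basis vector is supported in a single cell. Keep an echelon form for each cell, so that one product and one membership test cost $O(t^2)$.

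Examine every class $R\subseteq X\times Z$ with $X,Z$ tiny once, at a time when $P$ is clean. To do so, pick $z\in Z$ and test whether $Re_z\in\mathcal Ae_z$.

- If not, then $R\notin\mathcal A$. Register $R$ and $R^T$.
- If $Re_z=Ae_z$ with $A\in\mathcal A$, then $R=A1_Z$. Indeed, both matrices are class-constant, are supported on $V\times Z$, and agree in column $z$.

In both cases $R\langle P\rangle\subseteq\langle P\rangle$ holds at all later clean states, because multiplication by $1_Z$ preserves the span of a clean partition. So once all current classes between tiny fibres have been examined, all tiny triples are closed.

By (A), the first case occurs at most $2n$ times. Thus $n\sum_G|G|=O(n^2t^2)$. For each $z$, each generator must be applied to at most $t$ basis vectors, so the bases cost $O(n^2t^3)$. The $O(n^2)$ examinations cost $O(t^2)$ each. Unexamined classes are listed as they arise, either from a split or by scanning the rows and columns of a new cell. ∎

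We say that Lemmas 3 and 4 *settle* the partition. They hold for every value of $t$, so they prove Theorem 2 in the exact model.

## 4. The algorithm

Settle the input. Then repeat the following *step*.

1. If some large block is dirty, perform a *large round* (Section 6) and settle.
2. Otherwise, if there is an open triple, choose one $(X,Y,Z)$ of least scale, ordered so that $|X|\le|Z|$. Refine by $M_{XY}N_{YZ}$ and settle. Call this a *repair*.
3. Otherwise, output $P$.

The partitions between steps are called *checkpoints*. The data structures of Sections 5 and 6 are brought up to date at each checkpoint.

We will use the following observation twice.

> $(*)$ Fewer than $n^2/s$ steps split a class into two or more classes of size greater than $s$.

Indeed, the sets of size greater than $s$ that are ever classes form a forest under inclusion. It has fewer than $n^2/s$ leaves, and each such step creates a branching node.

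**Lemma 5.** There are $O(n^2/2^j)$ repairs of scale $j$. Given the triple, each product can be computed in time $\tilde O(g^{\omega-1}2^j)$. Thus there are $O(n^2/t)$ repairs, and their products cost $\tilde O(n^2g^{\omega-1})$ in total.

*Proof.* *Number of repairs.* A repair splits a class of $X\times Z$.

Suppose that $Z$ has scale $j$. Then either some fibre splits in this step, or all parts of that class have size at least $|Z|>2^{j-1}$. By $(*)$, there are $O(n+n^2/2^j)$ such repairs.

Suppose instead that $Z$ has smaller scale. Let $W$ be the union of the fibres of scale less than $j$. By the minimality of $j$, the classes inside $W\times W$, together with the identity, span a $*$-algebra. The repair splits one of these classes, and $W$ only grows with time. So the algebras at successive repairs of this kind form a strictly increasing chain. By (A), there are at most $2n$ of them.

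Since $t<2^j\le2n$, the counts follow.

*Cost of a product.* No large block is dirty, so $|X|\le g$. If $|Y|\le g$ or $|Z|\le g$, then (B) gives the bound by cutting the product into square products.

Now let $Y$ and $Z$ be large, and put $A=M_{XY}$ and $Q=AN_{YZ}$. The triples $(Y,X,Y)$ and $(Y,Y,Z)$ are closed, because $Y\times Y$ and $Y\times Z$ are large blocks. Hence
$$B=A^TQ=(A^TA)N_{YZ}$$
is class-constant. Compute one column of $B$ by two matrix–vector products, in time $O(g|Y|)$. Any entry of $B$ can now be looked up from its class.

Find a column basis $A_0$ of $A$, indexed by $Y_0\subseteq Y$. Then $|Y_0|\le g$, and $A_0^TQ$ consists of the rows $Y_0$ of $B$. The matrix $A_0^TA_0$ is invertible, since a nonempty sum of nonzero squares of rational functions over $\mathbb Q$ is nonzero. The columns of $Q$ lie in the column space of $A_0$, so
$$Q=A_0\,(A_0^TA_0)^{-1}\,(A_0^TQ).$$
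By (B) and (C), this takes time $\tilde O(g^{\omega-1}2^j)$. ∎

## 5. Finding open triples

We combine a dynamic form of Freivalds' test [5] with vertex sampling.

**Lemma 6.** With total maintenance time $\tilde O(n^3/t)$, and with high probability, we can do the following at every checkpoint:

- list all $k$ dirty large blocks in time $\tilde O((k+1)n)$;
- find an open triple of least scale, or report that none exists, in time $\tilde O(n)$.

*Proof.* Put each vertex into a set $\Omega$ independently with probability $\Theta(\log n/t)$. Assume that $|\Omega|=\tilde O(n/t)$ and that $\Omega$ meets every non-tiny fibre that ever occurs. This is justified at the end.

Let $\lambda(X)=|X\cap\Omega|/|X|$, and let $\Lambda=\sum_X\lambda(X)1_X$, summed over all fibres. Let $\operatorname{avg}$ replace each entry of a matrix by the mean over its class. For a union of fibres $K$, define
$$F_1^K=\Lambda M1_KN-\operatorname{avg}(1_\Omega M1_KN),$$
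$$F_2^K=M\Lambda1_KN-\operatorname{avg}(M1_{\Omega\cap K}N).$$

*Claim.*

1. If $X$ is not tiny, then $(F_1^Y)_{XZ}=0$ exactly when $(X,Y,Z)$ is closed.
2. If $Y$ is not tiny and $(Y,X,Z)$ is closed, then $(F_2^Y)_{XZ}=0$ exactly when $(X,Y,Z)$ is closed.

Let $Q=M_{XY}N_{YZ}$. In both cases, vanishing makes a nonzero multiple of $Q$ class-constant, so the triple is closed.

Conversely, let $Q$ be class-constant. In case 1, exactly a fraction $\lambda(X)$ of each class of $X\times Z$ lies in the rows $\Omega$. So $\operatorname{avg}(1_\Omega Q)=\lambda(X)Q$.

In case 2, a vertex $y\in Y$ contributes
$$\sum_{z\in Z}(M_{XY}^TT)(y,z)\,N(y,z)$$
to the sum of $Q$ over a class $T\subseteq X\times Z$. Since $(Y,X,Z)$ is closed, this is a row sum of a class-constant matrix, so it does not depend on $y$. The vertices of $\Omega\cap Y$ therefore contribute a fraction $\lambda(Y)$ of the total. This proves the claim.

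*Queries.* For unions of fibres $I,K,J$, put
$$D_i(I,K,J)=u_I^TF_i^Kv_J.$$
Different triples of fibres involve different monomials $\xi_c\eta_{c'}$, so they cannot cancel. Thus $D_i(I,K,J)\ne0$ exactly when $(F_i^Y)_{XZ}\neq0$ for some fibres $X\subseteq I$, $Y\subseteq K$, $Z\subseteq J$.

A *query set* is the union of the fibres whose names lie in a given dyadic interval and whose scales lie in a given interval. It is a *root* if the interval of names is the full range. There are $\tilde O(1)$ roots. Each vertex lies in $\tilde O(1)$ query sets, and changes its name or scale $O(\log n)$ times.

We support the evaluation of $D_i(I,K,J)$ in time $\tilde O(n)$ for query sets $I,K,J$, provided that $K$ is a root or that $I$ and $J$ are single fibres.

*The first term of $D_i$.* Maintain the vectors $u_I^TM$, $u_I^T\Lambda M$ and $Nv_I$ for all query sets $I$. The first term is then a sum of at most $n$ products.

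Renaming a pair costs $\tilde O(1)$. Moving a vertex between query sets costs $\tilde O(n)$. Changing $\lambda(X)$ also costs $\tilde O(n)$, using the stored vector $u_X^TM$. The total is $\tilde O(n^2)$.

*The second term of $D_i$.* This term is
$$\sum_{T\subseteq I\times J}\frac{u^TTv}{|T|}\,s_i(T,K),\tag{1}$$
summed over classes $T$. Here $s_i(T,K)$ is the sum of $M(x,y)N(y,z)$ over $(x,z)\in T$ and $y\in K$, subject to $x\in\Omega$ if $i=1$, and to $y\in\Omega$ if $i=2$.

Maintain $|T|$, $u^TTv$ and all nonzero $s_i(T,K)$, indexed by class names. There are $O(|\Omega|n^2)$ relevant vertex triples $(x,y,z)$. The contribution of such a triple changes only when one of its three pairs is renamed, or when $y$ changes name or scale. This happens $O(\log n)$ times, and affects $\tilde O(1)$ counters each time. The total is $\tilde O(n^3/t)$.

If $I$ and $J$ are single fibres, then (1) has at most $n$ terms, and we evaluate it directly.

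For roots $K$, maintain (1) itself for all $I,J$. Each class contributes to $\tilde O(1)$ of these totals, so each counter update costs a further $\tilde O(1)$. When a fibre changes name or scale, we also move the contributions of its $O(n)$ incident classes. This stays within the bound.

*Searching.* To list the dirty large blocks, use $D_1$ with $K=V$. Start with $I=J$ equal to the union of the large fibres. Bisect the name intervals, following the nonzero values.

To find an open triple, try the scales $j>\log t$ in increasing order, using only fibres of scale at most $j$.

- First use $D_1$ with $I$ restricted to non-tiny fibres.
- If its value is zero, every triple under consideration with a non-tiny first or last member is closed. Case 2 of the claim then applies, and we use $D_2$ with $K$ restricted to non-tiny fibres.

Tiny triples are closed by Lemma 4. A nonzero value is traced to a triple by bisecting $I$, then $J$, then $K$.

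Every answer used in these searches is determined by the named partition, not by $\Omega$. So the run with correct answers is independent of $\Omega$. That run has at most $2n$ fibres, and a union bound justifies our assumption on $\Omega$. ∎

## 6. Large rounds

Let $\kappa$ be the largest power of two with $64\kappa^2\le g$.

### Sketches and residuals

We use standard sparse recovery (compare [8]). For each power of two $k\le2n$, there is a random linear *$k$-sketch* of length $\tilde O(k)$, in which each coordinate affects $\tilde O(1)$ positions. From the sketch of a fixed vector $f$, in time $\tilde O(k)$ and with high probability, we can decide whether $f$ has at most $k$ nonzero entries, and recover $f$ if it does.

Explicitly, hash the coordinates into $2k$ buckets, independently $O(\log n)$ times. Each bucket stores $\sum f_z$, $\sum zf_z$ and $\sum\rho_zf_z$, where $V=\{1,\dots,n\}$ and the $\rho_z$ are new indeterminates. These sums recognize and decode the buckets that contain exactly one nonzero entry. The third sum also verifies whether all of $f$ has been recovered.

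For every $k$, every fibre $X$ and every vertex $y$, we store sparsely the sketches of $N_{\{y\}X}$ and $M_{X\{y\}}$. We also store the nonzero entries of $Tv$ for every class $T$. By the bound on renamings, maintaining all this costs $\tilde O(n^2)$.

Fix a dirty large block $X\times Z$ with $|X|\le|Z|$ and with $r$ classes. Put $Q=(MN)_{XZ}$. To *draw a residual*, choose a fresh uniformly random pair in each class $T$ of the block, and evaluate $Q$ there to get $q_T$. This takes time $O(rn)$ and implicitly defines
$$E=Q-\sum_Tq_TT.$$
The matrix $E$ is nonzero and lies in $\langle P^*\rangle$. Refining by $E$ is the same as refining by $Q$.

The $k$-sketch of row $x$ of $E$ is computed as follows. Multiply row $x$ of $M$ by the $n\times\tilde O(k)$ matrix of stored sketches for $Z$. Then subtract the sketch of row $x$ of $\sum_Tq_TT$, which takes time $\tilde O(n)$.

For soundness we use one fact. In a matrix of $\langle P^*\rangle$, the number of nonzero entries in a row is constant on each fibre of $P^*$, and the same holds for columns.

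### The two procedures

**CORRECT.** Draw a residual $E$. For $k=1,2,4,\dots$, compute the $k$-sketches of all its rows. Stop when the set $X_0$ of rows with at most $k$ nonzero entries has size at least $|X|/2$. Request that $X$ be split along $X_0$, and that $P$ be refined by the recovered matrix $E_{X_0Z}$.

Both requests are sound. Cut the products into pieces of shape $g\times g\times\sqrt g$. By (B), a call that stops at $k$ costs
$$\tilde O\big(n\,g^{\beta-5/2}\,|X|\,(k+\sqrt g)\big).\tag{2}$$

A call that merely separates a few vertices cannot pay this cost. The next procedure handles that case cheaply.

**PEEL.** If $r\ge\kappa$, fail. Otherwise make $\Theta(\log n)$ attempts, and fail if none returns a set. In each attempt, draw a residual $E$ and do the following.

- **(a)** Compute the $\kappa$-sketch of $Ev$. If $Ev$ has at most $\kappa$ nonzero entries, return its support, a subset of $X$.
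- **(b)** Let $E'$ be obtained from $E$ by zeroing all rows with more than $\kappa$ nonzero entries. Recover $\Theta(\kappa\log n)$ independent uniformly random rows of $E'$. Let $\hat\varphi_z$ be the fraction of them that are nonzero in column $z$, and put $H=\{z:\hat\varphi_z>1/(4\kappa)\}$. If $H\neq\emptyset$ and no $\hat\varphi_z$ lies in $[1/(16\kappa),1/(4\kappa)]$, return $H$, a subset of $Z$.

Part (a) costs $\tilde O(\kappa n)$, using the column sketches of $M$, the vector $Nv_Z$ from Lemma 6, and the vectors $Tv$. Part (b) costs $\tilde O(\kappa^2n)$. So PEEL costs $\tilde O(gn)$.

**The large round.** List the dirty large blocks. Keep one block $X\times Z$ from each transposed pair, with $|X|\le|Z|$. Initially no fibre is marked. Process the blocks in turn, holding $P$ fixed:

- If $X$ or $Z$ is marked, skip the block.
- Otherwise run PEEL. If it returns a set, request the corresponding fibre split and mark that fibre.
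- If PEEL fails, run CORRECT.

At the end, carry out all requests. The round has the following property.

> **(R)** Let $X,Z$ be large fibres that are not split in this step. Then every product of two old classes is constant on the new classes of $X\times Z$.

Indeed, if the block was dirty, then it or its transpose was handled by CORRECT, and all rows were recovered.

So every large round splits a fibre, or splits a class into classes of size greater than $g$. By $(*)$, there are $O(n^2/g)$ large rounds.

### When PEEL succeeds

Let $P'$ be a clean refinement of $P$. Suppose it has fibres $X'\subseteq X$ and $Z'\subseteq Z$ with $|X'|>|X|/2$ and $|Z'|>|Z|/2$. Let $r'$ be the number of its classes in $X'\times Z'$, and define the *loss*
$$\ell=|X\setminus X'|+|Z\setminus Z'|.$$
The next lemma holds for every block, dirty or not.

**Lemma 7.** (i) We have $r'\ge r$, with equality exactly when $T\cap(X'\times Z')$ is a single class of $P'$ for every old class $T\subseteq X\times Z$. (ii) If $\ell>0$, then $r\le\ell$.

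*Proof.* (i) The fraction of an old class that lies outside $X'\times Z'$ is at most
$$\frac{|X\setminus X'|}{|X|}+\frac{|Z\setminus Z'|}{|Z|}<1.\tag{3}$$
So every old class meets $X'\times Z'$.

(ii) By symmetry, assume that some vertex $x$ lies in a new fibre $X''\subseteq X\setminus X'$. All $r$ old classes meet row $x$. At most $|Z\setminus Z'|$ of them meet it outside $Z'$. At most $|X''|$ meet it inside $Z'$, because $X''\times Z'$ has at most $|X''|$ new classes. ∎

Call the dirty large block $X\times Z$ *peelable* if there are $P',X',Z'$ as above such that $\ell<\kappa$, $r'=r$, and $Q_{X'Z}\in\langle P'\rangle$. This property depends only on $P$ and the block.

**Lemma 8.** With high probability, any set returned by PEEL gives a proper and sound fibre split, and PEEL returns a set if the block is peelable.

*Proof.* The support of $Ev$ is the set of nonzero rows of $E$. So a set returned in (a) is a nonempty union of fibres of $P^*$, of size at most $\kappa<|X|$.

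For (b), note that $E'\in\langle P^*\rangle$. Let $\varphi_z$ be the true fraction of nonzero entries in column $z$ of $E'$. By Chernoff bounds, with high probability,
$$\varphi_z\ge\theta\ \Rightarrow\ \hat\varphi_z>\theta/2,\qquad \varphi_z\le\theta\ \Rightarrow\ \hat\varphi_z<2\theta$$
for all $z$ and all $\theta\in\{1/(2\kappa),\,1/(8\kappa),\,1/(64\kappa)\}$.

A returned set $H$ therefore equals $\{z:\varphi_z\ge1/(8\kappa)\}$, which is a union of fibres of $P^*$. Since $\sum_z\hat\varphi_z\le\kappa$, we have $|H|\le4\kappa^2<|Z|$.

Now let the block be peelable. As it is dirty, $\ell>0$, so $r<\kappa$ by Lemma 7(ii). By (3), with probability at least $1-r\kappa/g\ge63/64$, all pairs drawn for a residual lie in $X'\times Z'$. With high probability this happens in some attempt, unless PEEL has already returned. In that attempt $E$ vanishes on $X'\times Z'$, by Lemma 7(i).

If $E$ vanishes on all of $X'\times Z$, it has fewer than $\kappa$ nonzero rows, and (a) succeeds.

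Otherwise, note that each row in $X'$ has fewer than $\kappa$ nonzero entries, so it survives in $E'$. There are two kinds of columns.

- A column $z$ with a nonzero entry in $X'$ lies in a new fibre $Z''\subseteq Z\setminus Z'$. The matrix $E$ is nonzero on a whole $P'$-class of $X'\times Z''$, and this class has at least $|X'|/|Z''|$ entries in column $z$. Hence $\varphi_z\ge1/(2\kappa)$.
- Every other column has $\varphi_z\le\kappa/g\le1/(64\kappa)$.

A column of the first kind exists, so (b) succeeds. ∎

From now on, assume that the conclusions of Lemma 8 hold in every call. In particular, CORRECT is never run on a peelable block.

## 7. Bounding the calls to CORRECT

### An entropy inequality

Let $\mathcal A$ be a unital $*$-algebra on $\mathbb C^W$, where $W\subseteq V$. Suppose its irreducible modules have dimensions $d_i$ and occur in $\mathbb C^W$ with multiplicities $m_i$. Define
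$$\Phi(\mathcal A)=\sum_id_im_i\log(d_i/m_i).$$
Since $\sum_i d_im_i=|W|$, we have $|\Phi(\mathcal A)|\le|W|\log n$. Similar expressions occur in the entropy of inclusions studied by Pimsner and Popa [15].

Below, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm.

**Lemma 9.**

(a) Let $\mathcal A\subseteq\mathcal B$ be unital $*$-algebras on $\mathbb C^W$, and put $\delta=\Phi(\mathcal B)-\Phi(\mathcal A)$. Then $\delta\ge0$, and for every $B\in\mathcal B$ there is an $A\in\mathcal A$ with
$$\|B-A\|_F^2\le8\delta\|B\|^2.$$

(b) Let $W'\subseteq W$, and let $\mathcal A'$ be a unital $*$-algebra on $\mathbb C^{W'}$ that contains $1_{W'}\mathcal A1_{W'}$. Then
$$\Phi(\mathcal A')\ge\Phi(\mathcal A)-|W\setminus W'|(\log n+2).$$

*Proof.* (a) Let $(d_i,m_i)$ and $(d'_j,m'_j)$ be the parameters of $\mathcal A$ and $\mathcal B$. Let $p_i$ and $p'_j$ be their minimal central projections; these commute. Let $c_{ij}$ be the multiplicity of the $i$-th irreducible $\mathcal A$-module in the $j$-th irreducible $\mathcal B$-module. Then
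$$d'_j=\sum_ic_{ij}d_i,\qquad m_i=\sum_jc_{ij}m'_j,\qquad\operatorname{rank}(p_ip'_j)=c_{ij}d_im'_j.$$
It follows that
$$\delta=\sum_{c_{ij}>0}\operatorname{rank}(p_ip'_j)\left(\log\frac{d'_j}{d_i}+\log\frac{m_i}{m'_j}\right),$$
and both logarithms are nonnegative.

Call $(i,j)$ *good* if $c_{ij}>0$, $d'_j<2d_i$ and $m_i<2m'_j$. By the formulas for $d'_j$ and $m_i$, a good pair has $c_{ij}=1$, and no two good pairs share an $i$ or a $j$. Every other pair with $c_{ij}>0$ contributes at least $\operatorname{rank}(p_ip'_j)$ to $\delta$. So the projection $\pi=\sum_{\text{good}}p_ip'_j$ satisfies
$$\operatorname{rank}(1-\pi)\le\delta.$$

Let $(i,j)$ be good. In the $j$-th irreducible $\mathcal B$-module, $p_iBp_i$ acts on a single copy of the $i$-th irreducible $\mathcal A$-module. The algebra $p_i\mathcal A$ acts on this copy faithfully, as a full matrix algebra. So there is an $A_i\in p_i\mathcal A$ with
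$$p'_jA_i=p'_jp_iBp_i,\qquad\|A_i\|\le\|B\|.$$

Let $A$ be the sum of these $A_i$. As the good pairs form a matching, $\|A\|\le\|B\|$ and $\pi(B-A)\pi=0$. Thus $B-A$ has rank at most $2\delta$ and norm at most $2\|B\|$. This gives the inequality.

(b) Put $e=1_{W'}$, and let $\mathcal B$ be generated by $\mathcal A$ and $e$. The algebra $e\mathcal Be$ is spanned by the products $eA_1eA_2\cdots eA_ke$ with $A_1,\dots,A_k\in\mathcal A$. So it lies in $\mathcal A'$. By (a),
$$\Phi(\mathcal B)\ge\Phi(\mathcal A)\quad\text{and}\quad\Phi(\mathcal A')\ge\Phi(e\mathcal Be).$$

Passing from $\mathcal B$ to $e\mathcal Be$ keeps each multiplicity $m'_j$ and lowers $d'_j$ to some $d''_j\ge0$, where
$$\sum_jm'_j(d'_j-d''_j)=|W\setminus W'|.$$
For $1\le m\le n$, the function $d\mapsto d\log(d/m)$ changes by at most $\log n+2$ between consecutive integers in $[0,n]$. The bound follows. ∎

### Counting the calls

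When a fibre splits, at most one part keeps its scale. A *life* is a maximal chain of nested fibres of equal scale that occur at checkpoints. Lives of equal scale start from disjoint fibres. Hence
$$\sum_{\text{lives}}2^{\text{scale}}=O(n\log n).\tag{4}$$

**Lemma 10.** Fix two lives of large fibres, possibly equal, with scales $\log a\le\log b$. Then CORRECT is called $\tilde O(b/\sqrt g)$ times on blocks between them.

*Proof.* Follow the block $X\times Z$ from checkpoint to checkpoint while both lives last. A fibre that keeps its scale keeps more than half its vertices, so Lemma 7 applies to each step. The number $r$ of classes never decreases, and the losses sum to at most $2b$. Each step contains at most one call for this block or its transpose.

*Reduction to fixed fibres.* Discard the call, if any, in the step where one of the lives ends. Also discard the at most $2b/\kappa$ calls in steps with loss at least $\kappa$.

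Consider any other call. The set $X_0$ is a union of new fibres, $|X_0|\ge|X|/2$, and $|X'|>|X|/2$. So $X'\subseteq X_0$, and $Q_{X'Z}$ is class-constant after the step. The block was not peelable, so $r$ increases.

Discard the at most $\kappa$ such calls made while $r<\kappa$. Once $r\ge\kappa$, Lemma 7(ii) shows that every step has loss $0$ or at least $\kappa$. So the remaining calls lie in at most $2b/\kappa+1$ time intervals during which $X$ and $Z$ do not change. Each of them splits a class of $X\times Z$.

Put $h=\lceil2\log n\rceil$. In each interval, group the calls into *epochs* of $2h+1$ consecutive calls, discarding at most $2h$. We show that there are $O(\sqrt b\log n)$ epochs.

*One epoch.* Put $W=X\cup Z$. Let $S(P)$ be the span of the classes of $P$ inside $W\times W$. By (R), the step containing a call takes $P$ to a partition $P'$ with
$$S(P)\,S(P)\subseteq S(P').$$
The algebra generated by $S(P)$ has dimension at most $n^2$, so it is spanned by products of length at most $n^2$. Therefore, as in [13], it lies in the span of the classes after $h$ calls. Refinements made in between only enlarge that span.

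Let $P_0$ be the checkpoint at the start of the epoch. Let $P_1$ and $P_2$ be those just before and just after its middle call, and $P_3$ the one at its end. Let $\mathcal A$ and $\mathcal B$ be the $*$-algebras generated by $S(P_0)$ and $S(P_2)$. Then
$$\mathcal A\subseteq S(P_1)\subseteq\mathcal B\subseteq S(P_3).$$

Some class $T\subseteq X\times Z$ of $P_1$ contains a class $R$ of $P_2$ with $|R|\le|T|/2$. The squared Frobenius distance from $R$ to $S(P_1)$ is
$$|R|\,(1-|R|/|T|)\ge|R|/2,$$
and its distance to $\mathcal A$ is no smaller. The row sums of $R$ are $|R|/|X|$ and its column sums are $|R|/|Z|$, so
$$\|R\|^2\le\frac{|R|^2}{|X||Z|}.$$
With $\delta=\Phi(\mathcal B)-\Phi(\mathcal A)$, Lemma 9(a) gives
$$\delta\,|R|\ \ge\ \frac{|X||Z|}{16}\ \ge\ \frac{ab}{64}.\tag{5}$$

*Summing over epochs.* The pairs of $R$ are halved during the epoch. Hence
$$\sum|R|\le2ab\log n.$$

Let $W'$ and $\mathcal A'$ belong to the next epoch. Since $\mathcal B\subseteq S(P_3)$ and later partitions are finer, $1_{W'}\mathcal B1_{W'}\subseteq\mathcal A'$. By Lemma 9(b), the decreases of $\Phi$ between epochs sum to $O(b\log n)$. Also $|\Phi|\le2b\log n$ throughout. Hence
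$$\sum\delta=O(b\log n).$$

If there are $m$ epochs, then (5) and the Cauchy–Schwarz inequality give
$$m^2\,\frac{ab}{64}\le\Big(\sum\delta\Big)\Big(\sum|R|\Big)=O(ab^2\log^2n).$$
So $m=O(\sqrt b\log n)$.

The total number of calls is therefore $\tilde O(b/\kappa+\kappa+\sqrt b)$. This is $\tilde O(b/\sqrt g)$, because $\kappa=\Theta(\sqrt g)$ and $b>g$. ∎

**Lemma 11.** All large rounds together take expected time $\tilde O(n^3g^{\beta-5/2}+n^2g+n^3/g)$.

*Proof.* We first sum (2) over the calls to CORRECT. By Lemma 10 and (4),
$$\sum_{\text{calls}}|X|\sqrt g=\tilde O\Big(\sum_{\text{pairs of lives}}ab\Big)=\tilde O(n^2).$$

Next we bound $\sum|X|k$. For a given call, choose a most frequent value of $Q$ on each class of the block. Let $\mu$ be the number of pairs at which $Q$ differs from the value chosen for their class.

Each of these $\mu$ pairs is halved in this step. If its row is in $X_0$, this follows from refining by $E$. Otherwise it follows from $|X\setminus X_0|\le|X|/2$. Hence $\sum\mu\le2n^2\log n$.

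Suppose the values of $Q$ on a class $T$ have frequencies $f_1\ge f_2\ge\cdots$. The expected number of nonzero entries of $E$ on $T$ is
$$\sum_if_i(1-f_i/|T|)\le2(|T|-f_1).$$
So, given the past, $E$ has at most $2\mu$ nonzero entries in expectation. If CORRECT stops at $k>1$, then more than half the rows have more than $k/2$ nonzero entries. Thus $E$ has at least $|X|k/4$ nonzero entries.

It follows that $\sum|X|k$ has expectation $\tilde O(n^2)$. So CORRECT costs $\tilde O(n^3g^{\beta-5/2})$ in expectation.

A failed PEEL costs $\tilde O(gn)$, which is covered by the bound (2) for the call that follows it. Each successful PEEL splits a different fibre, so there are fewer than $n$ of them, and they cost $\tilde O(n^2g)$.

Each marked fibre causes at most $n/g$ blocks to be skipped, so listing the skipped blocks costs $\tilde O(n^3/g)$. Listing any other block is covered by the bound for running PEEL on it. ∎

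## 8. Proof of Theorems 1 and 2

**Correctness.** All refinements are sound, and the algorithm stops only at a coherent partition. So it outputs $P^*$.

**Time in the exact model.** There are $O(n^2/t)$ steps. The length of each refinement request is bounded by the time spent producing it. The costs are as follows.

| Task | Total time |
|---|---|
| Settling (Lemmas 3 and 4) | $\tilde O(n^2t^3)$ |
| Maintenance and searches (Lemma 6) | $\tilde O(n^3/t)$ |
| Repairs (Lemma 5) | $\tilde O(n^2g^{\omega-1})$ |
| Large rounds (Lemma 11) | $\tilde O(n^3g^{\beta-5/2}+n^2g+n^3/g)$ |

We have $t=\Theta(n^{1/4})$ and $g=\Theta(n^{35/64})$, and
$$\tfrac{35}{64}\cdot1.3714<\tfrac34,\qquad\tfrac{35}{64}\cdot0.4572>\tfrac14.$$
So every entry is $\tilde O(n^{11/4})$.

**Error probability.** The correct answer of a sparse recovery depends only on the vector. So, as with $\Omega$, the run with correct answers is independent of the hash functions. The samples in PEEL and CORRECT are fresh. A union bound over polynomially many events shows that no subroutine errs, with high probability.

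Stop a run when it exceeds a sufficiently large multiple of the expected time bound. By Markov's inequality, a run finishes with probability at least $1/2$. With $O(\log n)$ independent attempts we obtain a worst-case time bound and success with high probability.

**Removing the exact model.** Fix all random choices made so far. The run is then determined by which of polynomially many expressions vanish. These are matrix entries and their differences, the values $D_i$, the tests used in decoding sketches, and the minors that certify ranks and column bases. Add to this list all quantities by which we divide, including $\det(A_0^TA_0)$.

After clearing denominators, each expression is an integer polynomial of degree $n^{O(1)}$ whose coefficients have $n^{O(1)}$ bits. For Lemma 4, note that each basis vector is a product of at most $n$ generators with a unit vector.

Choose a random prime $p\in[n^c,2n^c]$, for a sufficiently large constant $c$. Replace the indeterminates by independent uniform elements of $\mathbb F_p$. A nonzero coefficient has only $n^{O(1)}$ prime divisors. So, with high probability, all nonzero polynomials on the list remain nonzero modulo $p$. By the Schwartz–Zippel lemma, they also evaluate to nonzero elements with high probability. The run over $\mathbb F_p$ then makes the same decisions as the exact run.

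The algorithms in (B) come from fixed bilinear identities over $\mathbb Q$, which remain valid modulo all large primes. Each operation in $\mathbb F_p$ costs $\tilde O(1)$. This proves Theorem 1. The same reduction, applied to Lemmas 3 and 4 alone, proves Theorem 2. ∎

**Remark.** Subcubic time does not depend on the precise constants in (B). Strassen's algorithm gives $\omega=\log7$ and $\beta=1+\omega/2$. With $g=\Theta(n^{2/(\omega+1)})$, the same table gives the exponent $4\omega/(\omega+1)<2.95$.
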